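\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ther}{Theorem}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\cp{\mathbf{CP}}
\def\cpbar{\overline{\mathbf{CP}}^{2}}
\def\KK{\mathcal{K}}
\def\OO{\mathcal{O}}
\def\veps{\varepsilon}

\begin{document}

\title[Stabilization distance of surfaces in $\cp^2\#\cp^2$]{Exotic surfaces in $\cp^2\#\cp^2$ at every stabilization distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no fixed number of trivial handles suffices to make topologically isotopic surfaces in
$\cp^2\#\cp^2$ smoothly isotopic. Every positive integer occurs as the exact number of handles needed, for a pair of
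closed oriented surfaces with simply connected complements. The surfaces are explicit, and one of them is a
stabilized connected sum of two plane algebraic curves. The lower bound comes from an adjunction inequality for
cycles of surfaces in four-manifolds with $b_2^+=2$, which requires no non-vanishing Seiberg-Witten invariant.
The same inequality gives exotic two-spheres in $S^2\times S^2\#S^2\times S^2$ at arbitrarily large
stabilization distance.
\end{abstract}

\maketitle

\section*{Introduction}
Smooth knotting of surfaces in four-manifolds disappears when enough handles are added. To {\em stabilize} a surface
is to form its connected sum with an unknotted torus in a small ball. The {\em stabilization distance} of two
surfaces of equal genus is the least $n$ for which they become smoothly isotopic after each is stabilized $n$ times.
Baykur and Sunukjian \cite{bs} showed that in a simply connected manifold this number is finite for homologous
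surfaces with simply connected complements. They also found that one stabilization undoes the usual constructions of
{\em exotic} surfaces, that is, surfaces which are isotopic topologically but not smoothly. This raised the question
whether one stabilization, or any bounded number, is always enough. Guth \cite{guth} answered it in the negative
for surfaces with boundary in the four-ball. For closed surfaces, Baraglia \cite{baraglia} found an obstruction to
isotopy in the Seiberg-Witten invariants of diffeomorphisms, and Auckly \cite{auckly} produced exotic pairs at
arbitrarily large distance. To our knowledge, all such closed examples depend on a non-vanishing gauge theoretic
invariant and lie in indefinite manifolds with $b_2>2$. In this paper we settle the question in the definite
manifold $\cp^2\#\cp^2$, and we compute the distance exactly.

\begin{ther}\label{distance}
For every $n\ge1$ there are closed connected oriented surfaces $\Sigma,\Sigma'\subset\cp^2\#\cp^2$ which have simply
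connected complements, are topologically isotopic, and have stabilization distance exactly $n$. After fewer than $n$
stabilizations they are not even related by a diffeomorphism of $\cp^2\#\cp^2$.
\end{ther}

The examples come from two ways of cutting $\cp^2\#\cp^2$ in half. A three-sphere separates it into neighborhoods of
two spheres of square $1$, and a real projective three-space separates it into neighborhoods of two spheres of
square $2$. In either case we take a complex curve in each half and join the two curves by a tube. The first
construction gives the connected sum of two plane curves. The second gives surfaces whose genus is the one found by
Marengon-Miller-Ray-Stipsicz \cite{mmrs}, following Ait Nouh \cite{aitnouh}, in their work on the minimal genus
problem. Theorem \ref{main-theorem} says that in the class $(a,b)$ these two surfaces become isotopic precisely when
they have been stabilized to genus
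$$\frac{a^2+b^2-3a-b}{2}+1.$$
The lower bound also applies to the other standard manifolds with $b_2^+=2$.

\begin{ther}\label{standard}
Let $X$ be a connected sum of copies of $\cp^2$, $\cpbar$ and $S^2\times S^2$ with $b_2^+(X)=2$. Then $X$ contains
exotic pairs of surfaces with simply connected complements at arbitrarily large stabilization distance. In
$S^2\times S^2\#S^2\times S^2$ the two surfaces can be taken to be spheres which are related by a diffeomorphism.
\end{ther}

Both results rest on the following inequality. We write $\chi_-(\Sigma)=\max\{0,-\chi(\Sigma)\}$, and we recall that
when $b_2^+=2$ the cone of classes of positive square is homotopy equivalent to a circle.

\begin{ther}\label{polygon}
Let $X$ be a smooth closed simply connected oriented four-manifold with $b_2^+(X)=2$. Let $\Sigma_i$, $i\in\Z/m$,
$m\ge3$, be connected oriented surfaces of positive self-intersection in $X$ such that
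\begin{itemize}
\item[(a)] $\Sigma_i$ and $\Sigma_{i+1}$ are transverse and have no negative intersection points;
\item[(b)] $\Sigma_i\cdot\Sigma_{i-1}+\Sigma_i\cdot\Sigma_{i+1}\le\Sigma_i^2$ for all $i$;
\item[(c)] the closed polygon with vertices $[\Sigma_i]$ winds an odd number of times around the positive cone.
\end{itemize}
If $c\in H^2(X)$ is characteristic and $c^2>\sigma(X)$, then at least one of the surfaces $\Sigma=\Sigma_i$ satisfies
\begin{equation}\label{adjunction}
\chi_-(\Sigma)\ge\Sigma^2-c\cdot\Sigma.
\end{equation}
\end{ther}

Strle \cite{strle} proved an inequality of this kind for $b_2^+$ disjoint surfaces of positive square; for $b_2^+=2$
it corresponds to the quadrilateral $\Sigma_1,\Sigma_2,-\Sigma_1,-\Sigma_2$. Konno \cite{konno} treated configurations
of surfaces of square zero by stretching necks in families. We obtain Theorem \ref{polygon} by blowing up and
applying Konno's method, and we include the full argument. That the failure of an adjunction inequality can obstruct
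isotopy, and continue to do so under stabilization, is the principle behind \cite{baraglia} and \cite{auckly}. The new
ingredient here is that a surface which can be cut into two pieces in two different ways is a vertex of an octagon to
which Theorem \ref{polygon} may be applied.

The paper has two parts. Part I contains the gauge theory and ends with the proof of Theorem \ref{polygon}. In
Part II we build the octagon (Proposition \ref{octagon}) and try it first on spheres in
$S^2\times S^2\#S^2\times S^2$. We then construct the surfaces in $\cp^2\#\cp^2$ together with their common
stabilization, and prove Theorems \ref{distance} and \ref{standard} in the last section.

\vskip5mm
\centerline{\large\sc Part I: Polygons of surfaces}

\section{The setup}\label{setup}
All four-manifolds are smooth, closed, oriented and simply connected. Surfaces are smoothly embedded, closed and
oriented, and they are connected unless written as a disjoint union. We denote by $-\Sigma$ the surface $\Sigma$ with
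the opposite orientation, and identify $H_2$ with $H^2$ by Poincar\'e duality.

For a four-manifold $W$ with $b_2^+(W)=2$ let
$$\KK(W)=\{x\in H^2(W;\R)\mid x\ne0,\ x^2\ge0\}.$$
If $P\subset H^2(W;\R)$ is a positive definite plane, then $P^\perp$ is negative definite, so the orthogonal
projection $\pi_P$ maps $\KK(W)$ to $P-\{0\}$. We call a loop in $\KK(W)$ {\em odd} if its projection has odd winding
number about $0$. This does not depend on $P$, because the space of positive planes is connected. Condition (a) of
Theorem \ref{polygon} puts the edges of the polygon in $\KK(X)$, and condition (c) means that the polygon is odd.

We prove Theorem \ref{polygon} by contradiction. The first step is to pass to surfaces of square zero.

\begin{lemma}\label{blowup}
Under the hypotheses of Theorem \ref{polygon}, suppose that (\ref{adjunction}) fails for every $\Sigma_i$. Then there
are a blow-up $W$ of $X$, a characteristic class $\hat c\in H^2(W)$ with $\hat c^2>\sigma(W)$, and surfaces
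$\hat\Sigma_i\subset W$ of square zero with the following properties. Consecutive surfaces are disjoint, the polygon
with vertices $[\hat\Sigma_i]$ is an odd loop in $\KK(W)$, and
\begin{equation}\label{violation}
m_i:=\hat c\cdot\hat\Sigma_i<-\chi_-(\hat\Sigma_i)\quad\hbox{for all $i$}.
\end{equation}
\end{lemma}
\begin{proof}
Move the surfaces by small isotopies so that they are pairwise transverse and no point lies on three of them. This
preserves (a). Mark all intersection points of consecutive surfaces. By (b) we can mark further points, each lying
on a single surface, so that $\Sigma_i$ contains exactly $\Sigma_i^2$ marked points. By (a), near each marked point
there are complex coordinates in which the surfaces through it are complex lines with their complex orientations.
Blow up the marked points, let $\hat\Sigma_i$ be the proper transforms, and put $\hat c=c-\sum E_k$, where the $E_k$
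are the exceptional classes.

Then $\hat c^2-\sigma(W)=c^2-\sigma(X)$ and $\hat\Sigma_i^2=0$, and consecutive surfaces are disjoint. Moreover
$m_i=c\cdot\Sigma_i-\Sigma_i^2$, which gives (\ref{violation}). A point on an edge of the new polygon has square zero
and pairs negatively with $\hat c$, so it lies in $\KK(W)$. For a positive plane $P\subset H^2(X;\R)$ the old and the
new polygon have the same projection.
\end{proof}

For the rest of Part I we work on $W$, drop the hats, and use the $\mathrm{Spin}^c$ structure with first Chern class
$c$. Given a metric, $c^+$ denotes the class of the self-dual part of the harmonic representative of $c$.

\section{A loop of metrics with long necks}\label{necks}
Choose tubular neighborhoods $D^2\times\Sigma_i$ so that consecutive ones are disjoint, and let
$N_i=[0,1]\times S^1\times\Sigma_i$ be a collar of the boundary inside the $i$th of them. Give $N_i$ the product metric
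$dr^2+d\theta^2+g_{\Sigma_i}$, where the circle has length $1$ and $g_{\Sigma_i}$ has constant curvature and area $1$.
To {\em stretch $N_i$ by $L\ge0$} is to replace $dr$ by $(1+L\beta(r))\,dr$, where $\beta\ge0$ is a fixed bump function
on $(0,1)$ of integral $1$. The result is a product neck of length $1+L$.

For each $i$ fix a metric $g_i$ on $W$ which is the product metric on $N_i$ and on $N_{i+1}$. Given $R>0$, consider
the following paths, with parameter $t\in[0,1]$:
\begin{itemize}
\item the metric $g_i$, with $N_i$ stretched by $(1-t)R$ and $N_{i+1}$ stretched by $tR$;
\item the metric $(1-t)g_i+tg_{i+1}$, with $N_{i+1}$ stretched by $R$.
\end{itemize}
Traversed in turn for $i=1,\ldots,m$, they form a loop $\Gamma_R$. Each metric in $\Gamma_R$ has one or two
distinguished necks $N_j$. These are disjoint and have lengths $\ell_j=1+L_j$, where $\sum L_j=R$. Outside them, the
metric belongs to a compact family which does not depend on $R$. In this section sums run over the distinguished
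necks, and $K$ denotes a constant independent of $R$ and of the point of the loop.

If $\alpha$ is a closed two-form, its integral over each slice $\{pt\}\times\Sigma_j$ of $N_j$ is
$[\alpha]\cdot\Sigma_j$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{slice}
\int_{N_j}\langle\alpha,vol_{\Sigma_j}\rangle^2\ge\ell_j\,([\alpha]\cdot\Sigma_j)^2.
\end{equation}
The next lemma is the neck stretching argument of Kronheimer and Mrowka \cite{km}.

\begin{lemma}\label{empty}
For large $R$ the unperturbed Seiberg-Witten equations have no solution, reducible or irreducible, for any metric in
$\Gamma_R$.
\end{lemma}
\begin{proof}
Let $(A,\Psi)$ be a solution and let $\alpha=\frac{\sqrt{-1}}{2\pi}F_A$, a closed form representing $c$. The
Weitzenb\"ock formula gives the standard estimate
$$\|\alpha^+\|^2\le\frac{1}{32\pi^2}\int_W s_-^2,$$
where $s_-$ is the negative part of the scalar curvature (see \cite{lebrun}). On $N_j$ the scalar curvature equals
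$4\pi\chi(\Sigma_j)$. Hence
$$\|\alpha\|^2=2\|\alpha^+\|^2-c^2\le\sum\ell_j\,\chi_-(\Sigma_j)^2+K.$$
On the other hand $\|\alpha\|^2\ge\sum\ell_jm_j^2$ by (\ref{slice}), and $m_j^2\ge\chi_-(\Sigma_j)^2+1$ by
(\ref{violation}). Therefore $R\le K$.
\end{proof}

To each metric in $\Gamma_R$ we associate the class $u=\sum L_j[\Sigma_j]$. It has square zero. Along the loop,
$u/R$ runs once around the polygon, pausing at the vertices.

\begin{lemma}\label{winding}
For large $R$ the classes $c^+$ of the metrics in $\Gamma_R$ form an odd loop in $\KK(W)$.
\end{lemma}
\begin{proof}
Let $\omega$ be the harmonic representative of $c$, and put $m_j^*=[*\omega]\cdot\Sigma_j$. For each $i$ the class $c$
has a closed representative which equals $m_jvol_{\Sigma_j}$ on $D^2\times\Sigma_j$ for $j=i,i+1$. Since $\omega$
minimizes the norm in its class,
$$\|\omega\|^2\le\sum\ell_jm_j^2+K.$$
The forms $vol_{\Sigma_j}$ and $*vol_{\Sigma_j}$ are pointwise orthonormal on $N_j$. Applying (\ref{slice}) to the
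closed forms $\omega$ and $*\omega$ therefore gives
$$\|\omega\|^2\ge\sum\ell_j\big(m_j^2+(m_j^*)^2\big).$$
It follows that $\sum L_j(m_j^*)^2\le K$. As $m_j\le-1$, we obtain
$$2\,c^+\cdot u=\sum L_j(m_j+m_j^*)\le-R+\sqrt{KR},$$
which is negative for $R>K$. For such $R$ we have $(c^+)^2>0$, $u^2=0$ and $(-c^+)\cdot u>0$. The segment from $-c^+$
to $u$ then lies in $\KK(W)$, so the loop $-c^+$ is homotopic to the odd loop $u$. Changing the sign does not change a
winding number in the plane.
\end{proof}

\section{Counting reducible solutions}
The following is the mod $2$ form of the wall crossing formula for families, due to Li and Liu \cite{liliu}. We recall
the proof.

\begin{proposition}\label{wall}
Suppose that $b_2^+(W)=2$ and $c^2>\sigma(W)$. If the unperturbed Seiberg-Witten equations have no solution along a
loop of metrics, then the corresponding loop $c^+$ in $\KK(W)$ is not odd.
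\end{proposition}
\begin{proof}
The Dirac operator has complex index $k=(c^2-\sigma(W))/8\ge1$. Extend the loop to a family of metrics $g_z$ over a
disk $D$. For a fixed positive plane $P$, the projection $\pi_P$ identifies each space of self-dual harmonic forms
with $P$. Perturb the curvature equation by a family of self-dual forms $\eta_z$ vanishing near $\partial D$. A
reducible solution exists over $z$ exactly when the (suitably normalized) harmonic part of $\eta_z$ equals $c^+$. It is
then unique up to gauge, since $b_1(W)=0$. So the reducible solutions correspond to the zeros of a map $D\to P$ which
equals $\pi_P(c^+)$ on $\partial D$. For generic $\eta$ these zeros are transverse, and we must show that their number
is even.

Adding a form $d^+a$ to $\eta_z$ does not move the zeros, and it changes the reducible connection by an arbitrary
one-form. We may therefore assume that the Dirac operator is surjective at each reducible solution. Indeed, if its
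kernel and cokernel are both non-zero, unique continuation provides a variation of the connection which lowers their
dimensions. We may also assume that the irreducible part of the parametrized moduli space is regular.

The parametrized moduli space is now compact, and empty over $\partial D$. Its irreducible part is a manifold of
dimension $2k-1$. Each reducible point has a neighborhood which is a cone on $\cp^{k-1}$, and on this link the base
point fibration is the Hopf bundle. Remove the open cones. The $(k-1)$st power of the Euler class of the base point
fibration vanishes mod $2$ on the boundary of what remains, while each link contributes $1$. Hence the number of
links is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polygon}]
If (\ref{adjunction}) fails for every surface, apply Lemma \ref{blowup} and take $R$ large. By Lemmas \ref{empty} and
\ref{winding}, the loop $\Gamma_R$ contradicts Proposition \ref{wall}.
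\end{proof}

\vskip1cm
\centerline{\large\sc Part II: Stabilization distance}

\section{Surfaces that split in two ways}
A {\em one-handle} on a possibly disconnected surface $F$ is an embedded copy of $D^2\times[0,1]$ which meets $F$
exactly in its two feet $D^2\times\{0,1\}$. To add it is to replace the feet by the tube $\partial D^2\times[0,1]$. We
always require that the orientation of $F$ extend over the tube. On the fundamental group of the complement, adding a
one-handle has the effect of identifying the meridians at the two ends of its core arc. We use two further known
facts.
\begin{itemize}
\item[(H)] If $\Sigma$ is connected and $\pi_1(X-\Sigma)$ is cyclic, generated by a meridian, then adding any
one-handle to $\Sigma$ gives a surface smoothly isotopic to the stabilization of $\Sigma$ (Boyle \cite{boyle}; see
also \cite{bs}).
\item[(T)] In a closed simply connected four-manifold, two homologous surfaces of the same genus with simply connected
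complements are topologically ambient isotopic (Boyer \cite{boyer}; see \cite[Section 6]{sunukjian}).
\end{itemize}

\begin{proposition}\label{octagon}
Let $b_2^+(X)=2$ and let $c$ be characteristic with $c^2>\sigma(X)$. Suppose that a surface $\Sigma\subset X$ is
obtained by adding one-handles to $F_1\sqcup F_2$, and also by adding one-handles to $G_1\sqcup G_2$. Assume that these
four surfaces have positive square and that $F_2^2+G_2^2\le\Sigma^2$. If the classes of
\begin{equation}\label{eight}
\Sigma,\ \ F_2,\ \ -F_1,\ \ -F_2,\ \ -\Sigma,\ \ -G_2,\ \ -G_1,\ \ G_2
\end{equation}
form an odd polygon, then at least one of these eight surfaces satisfies (\ref{adjunction}).
\end{proposition}
\begin{proof}
Choose a section of the normal bundle of $F_2$ with exactly $F_2^2$ zeros, all transverse, positive and away from the
feet of the one-handles. Arrange that over each foot the section is transverse to the handle. A small multiple of this
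section defines a parallel copy $F_2'$ of $F_2$ which misses $F_1$ and the handles. Thus $F_2'$ meets $\Sigma$
transversely in $F_2^2$ positive points. Define $G_2'$ in the same way, and replace $F_2$ and $G_2$ by $F_2'$ and
$G_2'$ throughout (\ref{eight}).

Reversing both of two surfaces preserves the signs of their intersections. So $\Sigma$ and $-\Sigma$ each meet their
two neighbors in $F_2^2$ and $G_2^2$ positive points, while the other four consecutive pairs are disjoint. Conditions
(a) and (b) of Theorem \ref{polygon} follow, and (c) holds by assumption.
\end{proof}

No assumption is made on how the surfaces $F_i$ meet the surfaces $G_j$. This is why the proposition obstructs
isotopy: an isotopy between two surfaces carries a splitting of one to a splitting of the other, and only the homology
classes and genera of the pieces need to be known.

\section{An example: spheres in $S^2\times S^2\#S^2\times S^2$}\label{spheres}
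Let $X=S^2\times S^2\#S^2\times S^2$. We write classes as $(x_1,y_1;x_2,y_2)$, with square $2x_1y_1+2x_2y_2$. Fix
$r\ge2$. Let $F_1$ and $F_2$ be graphs of maps $S^2\to S^2$, one in each summand, in the classes $(2r+2,1;0,0)$ and
$(0,0;r,1)$. Joining them by a one-handle gives a sphere $\Sigma$ in the class
$$\xi=(2r+2,1;r,1).$$
A factor sphere of the first summand meets $\Sigma$ transversely in one point, so $X-\Sigma$ is simply connected.

Put $c=(2,2;0,0)$ and $v=(1,-1;1,2)$. Then
$$c^2=8>\sigma(X),\qquad v^2=2,\qquad v\cdot c=v\cdot\xi=0.$$
The reflection $\rho(x)=x-(x\cdot v)v$ is an automorphism of the intersection form which fixes $c$ and $\xi$. By Wall's
theorem \cite{wall}, every automorphism of the form of $X$ is induced by a diffeomorphism. Let $\varphi$ induce $\rho$.
By (T), the spheres $\Sigma$ and $\varphi(\Sigma)$ are topologically isotopic.

\begin{proposition}\label{sphere-bound}
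The stabilization distance of $\Sigma$ and $\varphi(\Sigma)$ is at least $r$.
\end{proposition}
\begin{proof}
Suppose that the spheres are smoothly isotopic after $g<r$ stabilizations. Then the stabilized surface $\Sigma_g$ is
obtained by adding one-handles to $F_1\sqcup F_2$, and also to a pair of spheres $G_1\sqcup G_2$ with
$[G_i]=\rho[F_i]$. We have $F_2^2+G_2^2=4r\le6r+4=\xi^2$.

The first half of the polygon (\ref{eight}) is a path from $\xi$ to $-\xi$. The second half is its image under $\rho$,
traversed backwards. Project to the positive plane spanned by $\xi$ and $v$. The first half turns through an odd
multiple of $\pi$. Since $\rho$ acts on this plane as a reflection, the second half turns through the same angle. The
polygon is therefore odd.

Each of the spheres $\pm F_2$, $\pm G_2$, $-F_1$, $-G_1$ has positive square and non-positive pairing with $c$, so it
violates (\ref{adjunction}). So do $\pm\Sigma_g$, because
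$$\xi^2-|c\cdot\xi|=(6r+4)-(4r+6)=2r-2>\chi_-(\Sigma_g).$$
This contradicts Proposition \ref{octagon}.
\end{proof}

\section{Geometric constructions}\label{constr}
The intersection form of $\cp^2\#\cp^2$ has only finitely many automorphisms, and we will find the second splitting
by a direct construction. We begin with multiples of spheres.

Let $S$ be a sphere with $S^2=d>0$, and identify its tubular neighborhood $\nu(S)$ with the total space of
$\OO(d)\to\cp^1$, with fiber coordinate $w$. The non-singular curves
$$w^m+f_1w^{m-1}+\cdots+f_m=0,\qquad f_j\in H^0(\OO(jd)),$$
form a connected family, so they are all isotopic. We write $mS$ for any of them which lies close to $S$. It is
connected, and the adjunction formula gives
\begin{equation}\label{euler}
-\chi(mS)=m^2d-m(d+2).
\end{equation}

There is also a smooth description. Call a section $\tau$ of the normal bundle {\em positive} if its zeros are
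transverse and positive. For distinct small real numbers $t_1,\ldots,t_m$, the graphs of the sections $t_j\tau$ meet
only over the zeros of $\tau$, where they are modeled on $m$ complex lines through a point. Replace each of these
singularities by its Milnor fiber. For holomorphic $\tau$ the result is a curve in the family above. Since $S$ is a
sphere, any two positive sections are homotopic through positive sections. Hence the result is always isotopic to $mS$.

If two spheres $S$ and $S'$ of positive square meet transversely and positively, then so do $mS$ and $m'S'$. We denote
by $mS+m'S'$ the surface obtained by resolving their intersection points. Up to isotopy it depends only on the isotopy
class of the transverse pair $(S,S')$.

\begin{lemma}\label{multiples}
The multiples of spheres have the following properties.
\begin{itemize}
\item[(a)] If $S'$ is the graph of a positive section over $S$, then $mS+m'S'$ is isotopic in $\nu(S)$ to $(m+m')S$.
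\item[(b)] If $S$ and $S'$ are a line and a conic meeting transversely in $\cp^2$, then $mS+m'S'$ is isotopic, in a
neighborhood of $S\cup S'$, to a non-singular curve of degree $m+2m'$.
\item[(c)] If $S$ is obtained from disjoint spheres $S_1,S_2$ of positive square by adding a one-handle, then $mS$ is
obtained from $mS_1\sqcup mS_2$ by adding $m$ parallel copies of that handle.
\item[(d)] The group $\pi_1(\nu(S)-mS)$ is cyclic, generated by a meridian.
\end{itemize}
\end{lemma}
\begin{proof}
In (a) we may take the section to be holomorphic. In (b) we may take the parallel copies of $S$, and those of $S'$, to
be members of a pencil. In both cases $mS$ and $m'S'$ are then complex curves, and their intersection points are
resolved by a small perturbation of the product of their equations.

For (c), choose positive sections over $S_1$ and $S_2$ which on the feet agree with a normal vector field of the
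three-dimensional handle. Together with that vector field they define a positive section over $S$. The smooth
description of $mS$ now gives the claim.

For (d), represent $mS$ by $w^m=f$, where $f$ has simple zeros. Away from the fibers over these zeros, $\nu(S)-mS$ is a
bundle over a punctured sphere. Its fundamental group is generated by that of one fiber, together with small loops
around the removed fibers. The latter die when those fibers are put back. So $\pi_1(\nu(S)-mS)$ is generated by the
group of a fiber, which we may take close to a zero of $f$. Over a small disk about this zero the complement of the
curve is homotopy equivalent to $\C^2-\{z=w^m\}$, whose fundamental group is infinite cyclic.
\end{proof}

From now on $X=\cp^2\#\cp^2$, and we write classes as pairs of integers in the standard basis. Fix integers
$b,q\ge1$ and put
$$a=b+2q,\qquad p=b+q.$$

\begin{proposition}\label{common}
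There is a surface $C\subset X$ in the class $(a,b)$ which is obtained by adding $b$ one-handles to a union
$F_1\sqcup F_2$, and also by adding $q$ one-handles to a union $G_1\sqcup G_2$, where the pieces are as follows:
$$\begin{array}{c|cccc}
 & F_1 & F_2 & G_1 & G_2\\ \hline
\hbox{class} & (a,0) & (0,b) & (p,p) & (q,-q)\\
-\chi & a^2-3a & b^2-3b & 2p^2-4p & 2q^2-4q
\end{array}$$
Each handle joins the two components. If only one of the handles is added to $F_1\sqcup F_2$, or only one to
$G_1\sqcup G_2$, then the complement of the resulting surface has cyclic fundamental group of order $\gcd(a,b)$,
generated by a meridian.
\end{proposition}
\begin{proof}
{\em A model of $X$.} Let the circle act on $\cp^2$ by $\lambda[x:y:z]=[\lambda x:\lambda^{-1}y:z]$. In the chart
$z=1$ the orbits are the fibers of
$$\mu\colon\C^2\to\C\times\R,\qquad \mu(x,y)=(2xy,\,|x|^2-|y|^2),$$
and $|\mu|=|x|^2+|y|^2$. Remove the ball $|\mu|<1$ from $\cp^2$ and collapse each orbit on its boundary to a point. The
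orientation reversing map $(x,y)\mapsto(x,\bar y)$ turns these orbits into Hopf circles. The operation is therefore a
blow-up with the orientation reversed, and its result is $X$. The collapsed boundary is a line $H$ of the second
summand, which $\mu$ identifies with the unit sphere in $\C\times\R$.

For real $0\le t<1$ consider the two vertical rays
$$\{t\}\times\big(-\infty,-\sqrt{1-t^2}\,\big]\qquad\hbox{and}\qquad\{t\}\times\big[\sqrt{1-t^2},\infty\big),$$
bent slightly so that they reach the unit sphere radially. The closures in $X$ of their preimages are disjoint spheres
$S_t$ and $T_t$. We orient them as parts of the complex curve $2xy=tz^2$. The sphere $S_0$ is the connected sum of the
line $x=0$ with a line of the second summand, and we choose the basis so that its class is $(1,1)$. The sphere $T_0$
has degree one in the first summand and is disjoint from $S_0$, so its class is $(1,-1)$.

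The standard two-torus acts on $X$. The orbit space is a quadrilateral whose sides correspond, in order, to $S_0$, $H$,
$T_0$ and the line $z=0$. The hypersurface $Y=\{|x|=|y|\}$ lies over an arc joining the second side to the fourth. Hence
$Y$ divides $X$ into tubular neighborhoods of $S_0$ and $T_0$.

{\em A conic as a sum of two spheres.} Fix a small $\veps>0$, so that $S_\veps$ and $T_\veps$ are graphs of sections
over $S_0$ and $T_0$. Let $\Pi=(0,\infty)\times\R\subset\C\times\R$. The endpoints of the two rays with $t=\veps$ are
joined by an arc $\gamma\subset H$ lying in the half-plane $\Pi$. This arc misses $S_0$ and crosses $Y$ once. The normal
disk bundle of $H$ over $\gamma$ is a one-handle on $S_\veps\sqcup T_\veps$. Let $Q$ be the sphere obtained by adding it.

The sphere $Q$ lies over a curve in $\Pi$ which follows the lower ray, passes just outside the unit sphere, and
continues along the upper ray. Straighten this curve, inside $\Pi$ and outside the unit ball, to the line
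$\{2\}\times\R$, keeping both ends vertical. This gives an isotopy from $Q$ to the conic $Q'=\{xy=z^2\}$, which lies in
the first summand. Every sphere in the isotopy meets $S_0$ only at $[0:1:0]$. Near that point, in the chart $y=1$, it is
a curve $2x=tz^2$ with $\veps\le t\le2$.

Take $0<\delta\ll\veps$. Let $S$ be a small perturbation of $S_0$ which agrees with $S_0$ near $H$ and with the line
$\Lambda=\{x=\delta y\}$ outside the region $|\mu|<3/2$. Each sphere in the isotopy meets $S$ transversely in two
positive points. The pairs $(S,Q)$ and $(S,Q')$ are therefore isotopic, and $S_\veps$ is the graph of a positive section
over $S$. We define
$$C=bS+qQ.$$
Its class is $b(1,1)+q(2,0)=(a,b)$.

{\em The two splittings.} By Lemma \ref{multiples}(c), the surface $qQ$ is obtained from $qS_\veps\sqcup qT_\veps$ by
adding $q$ one-handles parallel to $\gamma$, and these miss $bS$. By Lemma \ref{multiples}(a), $bS+qS_\veps$ is isotopic
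to $pS$ on one side of $Y$. So, up to isotopy, $C$ is obtained from $G_1=pS$ and $G_2=qT_\veps$ by adding $q$
one-handles, each of which crosses $Y$ once.

On the other hand, $C$ is isotopic to $bS+qQ'$. The sphere $S$ is the connected sum of $\Lambda$ with a line $\Lambda'$
of the second summand, formed inside the region $|\mu|<2$, which misses $Q'$. Shrink the connected sum balls and move
them off the two lines. This exhibits $S$ as the result of adding to $\Lambda\sqcup\Lambda'$ a one-handle which misses
$Q'$ and crosses the connected sum three-sphere once. By Lemma \ref{multiples}(c) and (b), $C$ is obtained up to isotopy
by adding $b$ such handles to a non-singular plane curve $F_1$ of degree $a$ in the first summand and to
$F_2=b\Lambda'$. The Euler characteristics in the table follow from (\ref{euler}).

{\em The fundamental groups.} In each splitting the two pieces lie on opposite sides of a connected hypersurface.
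By Lemma \ref{multiples}(d), the complement of the piece on either side has cyclic fundamental group, generated by a
meridian. By van Kampen's theorem these two meridians generate the group of the complement of both pieces. A one-handle
which crosses the hypersurface once identifies them, so the resulting group is cyclic. It therefore equals the first
homology of the complement of a connected surface in the class $(a,b)$, which is $\Z/\gcd(a,b)$.
\end{proof}

\section{The main theorem}
Let $A$ be the surface obtained by adding one of the handles of Proposition \ref{common} to $F_1\sqcup F_2$. It is a
connected sum of plane curves of degrees $a$ and $b$. Let $B$ be obtained in the same way from $G_1\sqcup G_2$. The table
gives the genera
$$g(A)=\frac{a^2+b^2-3a-3b}{2}+2,\qquad g(B)=\frac{a^2+b^2}{2}-2a+2,$$
\begin{equation}\label{genusC}
g(C)=g(A)+b-1=g(B)+q-1=\frac{a^2+b^2-3a-b}{2}+1.
\end{equation}
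We denote by $A_g$ and $B_g$ the stabilizations of $A$ and $B$ which have genus $g$.

\begin{theorem}\label{main-theorem}
Let $a>b>0$ have the same parity, and let $g\ge\max\{g(A),g(B)\}$. The following are equivalent:
\begin{itemize}
\item[(i)] $A_g$ and $B_g$ are smoothly isotopic;
\item[(ii)] some diffeomorphism of $\cp^2\#\cp^2$ carries $B_g$ onto $A_g$;
\item[(iii)] $g\ge\frac12(a^2+b^2-3a-b)+1$.
\end{itemize}
\end{theorem}
\begin{proof}
The surface $C$ is obtained by adding one-handles to $A$, and also by adding one-handles to $B$. By Proposition
\ref{common} and (H), it is a stabilization of both. In view of (\ref{genusC}), this shows that (iii) implies (i).
Clearly (i) implies (ii).

Suppose that (ii) holds and that $g<g(C)$. By (\ref{genusC}) we then have $b\ge2$ and $q\ge2$. The diffeomorphism
preserves the orientation of $X$, because $\sigma(X)\ne0$. It therefore acts on $H_2(X)$ by a signed permutation which
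sends $(a,b)$ to $\pm(a,b)$. Since $a>b>0$, the action is by $\pm1$. Transport $G_1$ and $G_2$ by the diffeomorphism, and
reverse both of them if the sign is negative. We find that $\Sigma=A_g$ is obtained by adding one-handles both to
$F_1\sqcup F_2$ and to a union $G_1\sqcup G_2$, with classes and Euler characteristics as in the table.

We apply Proposition \ref{octagon} with $c=(3,1)$, for which $c^2=10>\sigma(X)$. We have
$$F_2^2+G_2^2=b^2+2q^2\le a^2+b^2=\Sigma^2.$$
The vertices of the polygon (\ref{eight}) are
$$(a,b),\ (0,b),\ (-a,0),\ (0,-b),\ (-a,-b),\ (-q,q),\ (-p,-p),\ (q,-q).$$
Let $\vartheta\in(0,\pi/4)$ be the argument of $(a,b)$. Followed continuously once around the polygon, the argument
takes the values
$$\vartheta,\quad\frac{\pi}{2},\quad\pi,\quad\frac{3\pi}{2},\quad\pi+\vartheta,\quad\frac{3\pi}{4},\quad
\frac{5\pi}{4},\quad\frac{7\pi}{4},\quad2\pi+\vartheta$$
at the vertices. The winding number is $1$, so one of the eight surfaces must satisfy (\ref{adjunction}).

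However, $b\ge2$ and $q\ge2$ give
\begin{align*}
F_2^2-|c\cdot F_2|&=b^2-b>\max\{0,\,b^2-3b\}=\chi_-(F_2),\\
G_2^2-|c\cdot G_2|&=2q^2-2q>\max\{0,\,2q^2-4q\}=\chi_-(G_2),
\end{align*}
so $\pm F_2$ and $\pm G_2$ violate (\ref{adjunction}). The surfaces $-F_1$ and $-G_1$ violate it because
$$F_1^2+c\cdot F_1=a^2+3a>\chi_-(F_1),\qquad G_1^2+c\cdot G_1=2p^2+4p>\chi_-(G_1).$$
Finally, $a\ge6$ implies $g\ge g(A)\ge1$, and so
$$\Sigma^2-|c\cdot\Sigma|=a^2+b^2-3a-b=2g(C)-2>2g-2=\chi_-(\Sigma).$$
Thus $\pm\Sigma$ violate (\ref{adjunction}) as well. This contradiction shows that (ii) implies (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{distance}]
Take $q=n+1$ and $b=2n+3$, so that $a=4n+5$ and $\gcd(a,b)=1$. By (\ref{genusC}),
$$g(A)=g(C)-2n-2<g(C)-n=g(B).$$
Let $\Sigma=A_{g(B)}$ and $\Sigma'=B$. These surfaces are homologous and have the same genus. Their complements are
simply connected by Proposition \ref{common}, so they are topologically isotopic by (T). By Theorem
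\ref{main-theorem} they are smoothly isotopic after $n$ stabilizations, and no diffeomorphism relates them after fewer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{standard}]
In the presence of a summand $\cp^2$ or $\cpbar$, a summand $S^2\times S^2$ can be exchanged for $\cp^2\#\cpbar$. Hence
$X$ is diffeomorphic either to $S^2\times S^2\#S^2\times S^2$ or to $\cp^2\#\cp^2\#k\cpbar$ for some $k\ge0$. The first
case was treated in Section \ref{spheres}.

In the second case take the surfaces of Theorem \ref{distance} and blow up $k$ points away from them. The complements
remain simply connected, so (T) applies. If the surfaces were smoothly isotopic after fewer than $n$ stabilizations,
we would obtain two splittings of one surface with the same classes and genera as in the proof of Theorem
\ref{main-theorem}. The class $c=(3,1,1,\ldots,1)$ has $c^2=10-k>\sigma(X)$, and the same computation contradicts
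Proposition \ref{octagon}.
\end{proof}

\begin{remark}
(a) We have $g(A)-g(B)=(a-3b)/2$. For $a>3b$ the connected sum of algebraic curves is therefore not of minimal genus,
as was shown in \cite{mmrs}. Theorem \ref{main-theorem} adds that any sequence of stabilizations, destabilizations and
isotopies leading from $A$ to the smaller surface $B$ must at some point raise the genus by $b-1$.

(b) The first class in which the theorem separates $A$ from $B$ is $(6,2)$. There both surfaces have genus $10$, which
is the minimal genus of the class by a result of Bryan \cite{bryan}.

(c) The argument needs $b_2^+=2$ for one of the two orientations. It gives no information about surfaces in $S^4$,
$\cp^2$, $S^2\times S^2$ or $\cp^2\#\cpbar$.
\end{remark}

\end{document}
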